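\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\pd}{\mathsf{PDS}}
\newcommand{\pds}{\mathsf{PDS}^*}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Bern}{\mathrm{Bern}}
\newcommand{\off}{\mathrm{off}}

\title{Detection-Recovery Gaps from Planted Clique\\ via a Single Convolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bresler and Jiang (2023) proved that the $k$-partite Planted Clique conjecture implies a detection-recovery gap for Planted Dense Subgraph (PDS). Their reduction rests on the spectral gap theorem for dense random regular digraphs, a Markov chain that samples such digraphs, and several stages of pre- and post-processing.

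We give a short, self-contained proof of their theorem over its whole parameter range. The reduction convolves each block of the adjacency matrix with one kernel on $\Z_m^2$, and the analysis needs only Hoeffding's inequality and Parseval's identity. A second kernel gives their detection-refutation gap. In a separate argument, we extend the recovery lower bound at constant edge density to the threshold conjectured by Chen and Xu.
\end{abstract}

\section{Introduction}

Many problems in high-dimensional statistics become solvable in principle well before any known efficient algorithm succeeds. Since the work of Berthet and Rigollet \cite{BR13}, reductions from Planted Clique have been a standard way to explain this. Such reductions naturally address detection. They are harder to construct when a planted structure is easy to detect and only its location seems out of reach. The following model is the basic example.

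\paragraph{Planted Dense Subgraph ($\pd$).} To sample from $\pd(n,k,p,q)$, choose a uniformly random set $S$ of $k$ out of $n$ vertices. Then include each edge independently, with probability $p$ inside $S$ and with probability $q<p$ elsewhere. \emph{Detection} means distinguishing this graph from $G(n,q)$, and \emph{recovery} means outputting $S$ exactly. In this paper $p$ and $q$ are bounded away from $0$ and $1$.

\subsection{Computational thresholds for $\pd$}

Write $k=\tilde\Theta(n^\beta)$ and $p-q=\tilde\Theta(n^{-\alpha})$, where the tilde hides powers of $\log n$.

\paragraph{Detection.} Counting edges succeeds when $\beta>\frac12+\frac\alpha2$. Reductions from Planted Clique show that this exponent is optimal \cite{MW15,BBH18}.

\paragraph{Recovery.} The known efficient algorithms stop at $\beta=\frac12+\alpha$. The \emph{PDS recovery conjecture} asserts that recovery is hard for smaller $\beta$ \cite{CX16,HWX15}. Bresler and Jiang \cite{BJ23} gave the first reduction that enters the region between the two thresholds. They proved that, for $\beta<\frac12+\frac23\alpha$, it is hard to distinguish $\pd$ from an Erd\H{o}s--R\'enyi graph of matching density. Hardness of recovery follows. This paper addresses the question:

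\begin{center}\emph{How little machinery does this detection-recovery gap require?}\end{center}

\subsection{Contributions}

\begin{itemize}
\item We reprove the main theorem of \cite[Section 3]{BJ23} and its recovery corollary, under the same assumption and for all of the same exponents (Theorem~\ref{thm:main} and Corollary~\ref{cor:rec}). The entire proof is in Appendices~\ref{app:lem} and~\ref{app:main}. The table shows what it replaces.

\begin{center}\small
\begin{tabular}{p{0.49\textwidth}|p{0.36\textwidth}}
In \cite{BJ23} & Here\\ \hline
Spectral gap of random regular digraphs \cite{TY19}, and rapid mixing of the switch chain & Hoeffding's inequality for one random subset of $\Z_m$\\[2pt]
Graph cloning, and hiding a planted diagonal in a larger matrix \cite{BBH19,BB20} & Row sums\\[2pt]
Thresholding, a Taylor estimate for the Gaussian CDF, and a change of density & One linear rounding step\\[2pt]
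Densest-subgraph estimates to pass from recovery to detection & Reading the clique off the recovered set
\end{tabular}
\end{center}

\item Changing the kernel gives the detection-refutation gap of \cite{BJ23} (Theorem~\ref{thm:ref}).

\item With one further idea, we derive the PDS recovery conjecture for constant $q$ and $\sqrt n\le k\le n/4$ from the same assumption (Theorem~\ref{thm:full}). To our knowledge this is new. The other results do not depend on it.
\end{itemize}

\subsection{Reductions and Related Evidence}

\paragraph{Average-case reductions.} The closest work is \cite{BJ23}, and we know of no other proof of its theorem. We keep its target problem and its observation that recentering a product design lowers the operator norm. Applying a linear map to Gaussian data and then whitening the noise is the Bernoulli rotation method of Brennan and Bresler \cite{BB20}. The passage from bits to Gaussians goes back to \cite{MW15,BBH18}; we implement it with the standard reflection coupling. Producing diagonal entries by averaging is an older device, mentioned in \cite{BB19}. That random subsets of a group have small Fourier coefficients is classical; see, for example, \cite{AR94}. We prove each of these tools in the form that we need.

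\paragraph{Restricted algorithms.} Schramm and Wein \cite{SW22} established the conjectured recovery threshold for low-degree polynomials, and they also studied moment-matched null hypotheses. Li \cite{Li26} obtains the threshold conditionally on a low-degree heuristic.

\subsection{The Hardness Assumption}

Let $U=[\ell]\times\Z_m$, viewed as $\ell$ known \emph{parts} of size $m$. The $k$-partite Planted Clique problem ($k$-PC) asks to distinguish two graphs on $U$. Under $H_0$ the graph is $G(\ell m,\frac12)$. Under $H_1$ we also place a clique on
\[
C=\{(i,t_i): i\in[\ell]\},\qquad t_1,\dots,t_\ell\ \text{independent and uniform in }\Z_m .
\]
We write $\ell$ for the clique size, keeping $k$ for the dense subgraph.

\begin{conjecture}[$k$-PC \cite{BB20}]\label{conj}
If $\ell m\to\infty$ and $\limsup\log_{\ell m}\ell<\frac12$, then every sequence of randomized polynomial-time tests for this problem has Type I+II error at least $1-o(1)$.
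\end{conjecture}

\section{Overview of the Reduction}

\paragraph{Notation.} Let $L=\log n$. For a vector $v$, let $\Bern(v)$ be the product of the laws $\Bern(v_e)$; scalars are added to vectors entrywise. For a symmetric matrix $M$, let $\off(M)$ be the vector of its off-diagonal entries, one for each unordered pair. The norm $\|\cdot\|$ is Euclidean for vectors and is the operator norm for linear maps. Matrices that occur as inputs or outputs of a map carry the Frobenius norm, so $\|\off\|\le1$. All distances between laws are in total variation. As is customary, algorithms may use real arithmetic and sample Gaussians.

Let $x=\one_C$ and $y_C=\off(xx^\top)$. The edge vector of the input graph has law $\Bern(\frac{1+y}2)$, where $y=0$ under $H_0$ and $y=y_C$ under $H_1$ given $C$.

\subsection{Target hypotheses}

Fix $p_0\in(0,1)$, and write $\rho=k/n$ and $\lambda=p-q$. The mean-corrected problem $\pds$ of \cite{BJ23} is to test
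\begin{equation}\label{eq:target}
G(n,p_0)\quad\text{against}\quad\pd(n,k,p,q),\qquad\text{where } q=p_0-\lambda\rho^2,\quad p=q+\lambda .
\end{equation}
Given $S$, the alternative is $\Bern(p_0+\theta_S)$, where
\[
\theta_S=\lambda\big(\off(\one_S\one_S^\top)-\rho^2\big).
\]

\subsection{Transforming the signal}

Any linear map of small norm can be applied to the unknown vector $y$, and the output again has independent bits.

\begin{lemma}[Linear maps of planted bits]\label{lem:lin}
For vectors with at most $n^2$ coordinates, there are randomized polynomial-time maps, not depending on $y$ or $\theta$, that send
\begin{enumerate}
\item[(a)] $\Bern(\frac{1+y}2)$ to within $o(1)$ of $\N(y,L^2I)$, for every $0/1$ vector $y$;
\item[(b)] $\N(y,\sigma^2I)$ to $\N(Ty,L^{-2}I)$, for every $y$, given a linear map $T$ with $\sigma\|T\|\le1/L$;
\item[(c)] $\N(\theta,\sigma^2I)$ to within $o(1)$ of $\Bern(p_0+\theta)$, if $\sigma=O(1/L)$ and $\|\theta\|_\infty\le\frac12\min(p_0,1-p_0)$.
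\end{enumerate}
The errors are uniform in $y$ and $\theta$. In particular, if $\|T\|\le L^{-2}$ and $\|Ty\|_\infty=o(1)$, then their composition sends $\Bern(\frac{1+y}2)$ to within $o(1)$ of $\Bern(p_0+Ty)$.
\end{lemma}

Since $T0=0$, the null hypothesis always maps correctly. It remains to find a linear map $T$ of norm at most $L^{-2}$ that sends each $y_C$ to some $\theta_S$.

\subsection{Filling the diagonal}

A graph has no diagonal entries, but the diagonal of $xx^\top$ is a linear function of $y_C$.

\begin{lemma}[Diagonal from row sums]\label{lem:diag}
Let $2\le\ell\le m$. Define a symmetric $U\times U$ matrix $D(y)$ by $D(y)_{uv}=y_{uv}$ for $u\ne v$ and $D(y)_{uu}=\frac1{\ell-1}\sum_{v\ne u}y_{uv}$. Then $D(y_C)=xx^\top$ and $\|D\|\le4\sqrt{m/\ell}$.
\end{lemma}

\subsection{Design by convolution}

Each $m\times m$ block of $xx^\top$ contains a single $1$. Convolving the block with $\one_{A\times A}$, for a set $A\subset\Z_m$ of size $d$, spreads this entry over a $d\times d$ submatrix. The norm of a convolution is the largest absolute value of a Fourier coefficient of its kernel. Here this is $d^2$, at frequency zero. The mean correction in \eqref{eq:target} deletes exactly that coefficient, and for a random $A$ all the others are $\tilde O(d^{3/2})$. This is the origin of the factor $\frac23$ in the theorem.

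\begin{lemma}[A Fourier-flat set]\label{lem:flat}
Let $A$ be a uniformly random $d$-subset of $\Z_m$, and let $\widehat A(\xi)=\sum_{a\in A}e^{2\pi\mathrm{i}\xi a/m}$. With probability at least $1-4m^{-3}$, every $\xi\ne0$ satisfies $|\widehat A(\xi)|\le4\sqrt{d\log m}$.
\end{lemma}

\section{Hardness of Mean-corrected Detection and of Recovery}

We can now state the main result. The reduction itself is Theorem~\ref{thm:red} in Appendix~\ref{app:main}.

\begin{theorem}[Hardness of $\pds$ \cite{BJ23}]\label{thm:main}
Assume Conjecture~\ref{conj}. Let $p_0\in(0,1)$, $\alpha\ge0$ and $\beta\in(0,1)$, with $\beta<\frac12+\frac23\alpha$. There is a sequence of parameters $(n,k,p,q)$ satisfying \eqref{eq:target}, with $n\to\infty$, such that:
\begin{itemize}
\item $k=\Theta(n^\beta)$ and $p-q=n^{-\alpha}/\log^3n$;
\item every sequence of randomized polynomial-time tests between $G(n,p_0)$ and $\pd(n,k,p,q)$ has Type I+II error at least $1-o(1)$.
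\end{itemize}
\end{theorem}

\begin{corollary}[Hardness of recovery \cite{BJ23}]\label{cor:rec}
Under the same assumptions and along the same sequence, every randomized polynomial-time algorithm recovers the planted set of $\pd(n,k,p,q)$ with probability $o(1)$.
\end{corollary}

Thus detection is easy and recovery is hard for $\frac12+\frac\alpha2<\beta<\frac12+\frac23\alpha$. The corollary in \cite{BJ23} also assumes $\alpha<\beta$, which our proof does not use.

\section{Hardness of Refutation}

A \emph{refutation algorithm at level $\tau$} must output $1$ on every graph that has a $k$-vertex subgraph of edge density at least $\tau$. Its goal is to output $0$ on $G(n,p_0)$. Following \cite{BJ23}, we confront it with the imbalanced stochastic block model (ISBM), whose hardness was studied in \cite{BB20}. This model is $\Bern(p_0+\lambda\,\off(ww^\top))$, where $w=\one_S-\rho$ and $S$ is a uniformly random $k$-set.

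\begin{theorem}[Hardness of ISBM and of refutation \cite{BJ23}]\label{thm:ref}
Assume Conjecture~\ref{conj}. Let $p_0\in(0,1)$ and $\beta\in[\frac12,1)$, with $\beta<\frac12+\alpha$. There is a sequence with $n\to\infty$, $k=\Theta(n^\beta)$ and $\lambda=n^{-\alpha}$ along which:
\begin{itemize}
\item polynomial-time tests between $G(n,p_0)$ and the ISBM have Type I+II error at least $1-o(1)$;
\item if $\alpha<\beta$, every polynomial-time refutation algorithm at level $p_0+\lambda/2$ outputs $0$ on $G(n,p_0)$ with probability $o(1)$.
\end{itemize}
\end{theorem}

\section{Recovery up to the Conjectured Threshold}

The exponent in Theorem~\ref{thm:main} is optimal, because beyond it the variance of the degrees solves $\pds$ \cite{BJ23}. For recovery we can go further by letting the reduction simulate this degree information itself.

\begin{theorem}[PDS recovery conjecture at constant density]\label{thm:full}
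Assume Conjecture~\ref{conj}. Fix $q\in(0,1)$ and $\varepsilon\in(0,\frac14)$. Let $k$ and $p$ be any sequences with
\[
\sqrt n\le k\le n/4\qquad\text{and}\qquad 0<p-q\le n^{-2\varepsilon}\,\frac{\sqrt n}{k}.
\]
Then every randomized polynomial-time algorithm recovers the planted set of $\pd(n,k,p,q)$ with probability $o(1)$.
\end{theorem}

The reduction first samples a few very noisy observations of $s=\one_S$. It then attaches to each input vertex a sample from the resulting posterior, so that the clique selects $s$. If $\pi$ is the posterior mean, the input graph has to supply only the centered matrix $(s-\pi)(s-\pi)^\top$. The rest of $ss^\top$ is affine in $s$ and is built from the observations. The proof is in Appendix~\ref{app:full}. Its successive conditioning is inspired by Bolthausen's analysis of iterative algorithms \cite{Bol14} and resembles stochastic localization \cite{Eld13}.

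\section{Open Problems}
\begin{enumerate}
\item Does Theorem~\ref{thm:full} have an analogue at the conjectured threshold when $q=n^{-\Omega(1)}$? Our rounding step loses too much signal there.
\item Is there an equally direct reduction from ordinary Planted Clique? We use the partition to keep the sets attached to different clique vertices disjoint.
\end{enumerate}

\appendix

\section{Proofs for the Three Lemmas}\label{app:lem}

Throughout the appendices, $n$ is sufficiently large.

\begin{proof}[Proof of Lemma~\ref{lem:lin}]
The maps in (a) and (c) act independently on each coordinate. Since $n^2e^{-\Omega(L^2)}=o(1)$, an error of $e^{-\Omega(L^2)}$ per coordinate suffices.

(a) Let $\varphi_b$ be the density of $\N(b,L^2)$. Then $\varphi_1(1-z)=\varphi_0(z)$ and $\varphi_0(z)/\varphi_1(z)=e^{-(z-1/2)/L^2}$. Draw $Z\sim\N(1,L^2)$. If the input bit is $0$ and $Z>\frac12$, replace $Z$ by $1-Z$ with probability
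\[
\min\big\{1,\ 2\big(1-\varphi_0(Z)/\varphi_1(Z)\big)\big\}.
\]
If the bit is always $1$, the output has density $\varphi_1$. Suppose that the bit is fair. For $0<z-\frac12\le L^2\log2$, the rule moves density $\varphi_1(z)-\varphi_0(z)$ from $z$ to $1-z$. This leaves $\varphi_0(z)$ at $z$ and $\varphi_1(z)=\varphi_0(1-z)$ at $1-z$. So the output density equals $\varphi_0$ on $\{|z-\frac12|\le L^2\log 2\}$, a set of $\varphi_0$-mass $1-e^{-\Omega(L^2)}$.

(b) Apply $T$ and add independent noise $\N(0,L^{-2}I-\sigma^2TT^\top)$. This covariance is positive semidefinite by assumption.

(c) Given a coordinate $Z\sim\N(\theta_e,\sigma^2)$, output $1$ with probability $p_0+Z$, clipped to $[0,1]$. Without clipping, the mean would be exactly $p_0+\theta_e$. With $c=\frac12\min(p_0,1-p_0)$, clipping changes the mean by at most $\E(|Z-\theta_e|-c)_+=e^{-\Omega(L^2)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:diag}]
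The sum $\sum_{v\ne u}(y_C)_{uv}$ equals $(\ell-1)x_u$, so $D(y_C)=xx^\top$. By Cauchy--Schwarz in each row,
\[
\|D(y)\|_F^2\le2\|y\|^2+\frac{\ell m}{(\ell-1)^2}\cdot2\|y\|^2\le\frac{10m}{\ell}\|y\|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
For $\xi\neq0$, the real and imaginary parts of $\widehat A(\xi)$ are each a sum of $d$ draws without replacement from a mean-zero population in $[-1,1]$. By Hoeffding's inequality \cite[Theorems 2 and 4]{Hoe63}, such a sum exceeds $t$ in absolute value with probability at most $2e^{-t^2/(2d)}$. Take $t=\sqrt{8d\log m}$ and a union bound over the fewer than $2m$ sums.
\end{proof}

\section{Proofs for Detection and Recovery}\label{app:main}

\subsection{The reduction to $\pds$}

\begin{theorem}[Reduction to $\pds$]\label{thm:red}
Let $2\le\ell\le m$ and $1\le d<m$. Put $n=\ell m$ and $k=\ell d$, and suppose that
\begin{equation}\label{eq:cond}
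0<\lambda\le\frac{\sqrt{\ell/m}}{16\,d^{3/2}L^{5/2}} .
\end{equation}
There is a randomized polynomial-time map that chooses a $d$-set $A\subset\Z_m$ and transforms a $k$-PC instance into a graph on $U$, with the following guarantee. With probability $1-o(1)$ over $A$, the output is within $o(1)$ of $G(n,p_0)$ under $H_0$, and within $o(1)$ of $\Bern(p_0+\theta_S)$ under $H_1$ given $C$, where
\begin{equation}\label{eq:S}
S=\bigcup_{i=1}^\ell\{i\}\times(A+t_i).
\end{equation}
\end{theorem}

\begin{proof}
Draw $A$ uniformly, and output an arbitrary graph if it fails the bound of Lemma~\ref{lem:flat}. Note that $\rho=d/m$. Define the kernel $f=\lambda(\one_{A\times A}-\rho^2)$ on $\Z_m^2$. For a $U\times U$ matrix $M$, let $f*M$ be the blockwise convolution
\[
(f*M)_{(i,a),(j,b)}=\sum_{a',b'\in\Z_m}f(a-a',b-b')\,M_{(i,a'),(j,b')}.
\]
It is symmetric whenever $M$ is. The reduction is Lemma~\ref{lem:lin} applied with
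\[
Ty=\off\big(f*D(y)\big).
\]

\emph{Signal.} Block $(i,j)$ of $D(y_C)=xx^\top$ has a single $1$, at position $(t_i,t_j)$. So the entry of $Ty_C$ at the pair $\{(i,a),(j,b)\}$ is $f(a-t_i,b-t_j)$. That is, $Ty_C=\theta_S$. Its entries have absolute value at most $\lambda=o(1)$.

\emph{Norm.} We have $\widehat f(0,0)=\lambda(d^2-\rho^2m^2)=0$. At any other frequency $(\xi,\xi')$, one coordinate is nonzero, so
\[
|\widehat f(\xi,\xi')|=\lambda\,|\widehat A(\xi)|\,|\widehat A(\xi')|\le\lambda\cdot d\cdot4\sqrt{dL}.
\]
By Parseval's identity in each block, $M\mapsto f*M$ has norm $\max|\widehat f|$. Lemma~\ref{lem:diag} and \eqref{eq:cond} now give $\|T\|\le16\lambda d^{3/2}\sqrt{Lm/\ell}\le L^{-2}$.
\end{proof}

The signal allowed by \eqref{eq:cond} is smaller than in \cite{BJ23} by a factor of order $L^2\sqrt{m/\ell}$. This does not affect the range of exponents, because $\log_n\ell$ can be taken arbitrarily close to $\frac12$.

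\subsection{Proof of Theorem~\ref{thm:main}}

Let $m$ run over the primes. For a constant $\kappa\in(0,\frac12)$ with $\kappa\le\beta$, chosen below, put
\begin{equation}\label{eq:par}
\ell=\lceil m^{\kappa/(1-\kappa)}\rceil,\qquad n=\ell m,\qquad d=\lceil n^{\beta-\kappa}\rceil,\qquad k=\ell d,
\end{equation}
and let $\lambda=n^{-\alpha}L^{-3}$. Then $\ell=\Theta(n^\kappa)$, so Conjecture~\ref{conj} applies. Also $k=\Theta(n^\beta)$, and $d<m$ because $\beta<1$.

If $\beta\ge\frac12$, choose $\kappa$ so close to $\frac12$ that $\frac32(\beta-\kappa)+(\frac12-\kappa)<\alpha$. This is possible because $\beta<\frac12+\frac23\alpha$. Then \eqref{eq:cond} holds, and Theorem~\ref{thm:red} applies.

If $\beta<\frac12$, the clique need not be enlarged. Take $\kappa=\beta$, so that $d=1$, and take $A=\{0\}$, so that $S=C$. The map
\[
Ty=\lambda\Big(y-\rho^2\tbinom\ell2^{-1}\textstyle\sum_ey_e\Big)
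\]
sends $y_C$ to $\theta_C$. Its norm is at most $\lambda\big(1+\rho^2\binom n2/\binom\ell2\big)\le3\lambda\le L^{-2}$. So Lemma~\ref{lem:lin} gives the conclusion of Theorem~\ref{thm:red} directly.

In both cases, relabel the output by a uniformly random permutation, which makes $S$ a uniformly random $k$-set. The two $k$-PC hypotheses are now mapped to within $o(1)$ of the two hypotheses in \eqref{eq:target}. Any polynomial-time test for \eqref{eq:target} therefore gives a test for $k$-PC with the same error up to $o(1)$. By Conjecture~\ref{conj}, this error is at least $1-o(1)$. \qed

\subsection{Proof of Corollary~\ref{cor:rec}}

Since $m$ is prime and $0<d<m$, the translates of $A$ are distinct. Hence $C$ can be read off from the set $S$ in \eqref{eq:S}.

Suppose that an algorithm recovers the planted set with probability $\delta_n$. Given a $k$-PC instance, run the reduction and then the algorithm, undo the relabeling, and try to read off one vertex from each part. Accept if this succeeds and these vertices form a clique in the input graph. Under $H_1$ we accept with probability at least $\delta_n-o(1)$. Under $H_0$ such a clique exists with probability at most $m^\ell2^{-\binom\ell2}=o(1)$. Conjecture~\ref{conj} forces $\delta_n=o(1)$. \qed

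\section{Proofs for Refutation}

\begin{proof}[Proof of Theorem~\ref{thm:ref}]
In the proof of Theorem~\ref{thm:red}, use the kernel $f(a,b)=\lambda(\one_A(a)-\rho)(\one_A(b)-\rho)$. Then $Ty_C=\lambda\,\off(ww^\top)$ with $w=\one_S-\rho$. Now $\widehat f$ vanishes when either frequency is zero, so $\max|\widehat f|\le16\lambda dL$ and $\|T\|\le64\lambda dL\sqrt{m/\ell}$. Use the parameters \eqref{eq:par}, with $\kappa$ so close to $\frac12$ that $(\beta-\kappa)+(\frac12-\kappa)<\alpha$. Then $\|T\|\le L^{-2}$, and the first claim follows as in Theorem~\ref{thm:main}.

In the ISBM, the edge density of $S$ has mean $p_0+\lambda(1-\rho)^2=p_0+(1-o(1))\lambda$. Its standard deviation is $O(1/k)$, which is $o(\lambda)$ when $\alpha<\beta$. By Chebyshev's inequality, a refutation algorithm outputs $1$ on the ISBM with probability $1-o(1)$. By the first claim, it does the same on $G(n,p_0)$.
\end{proof}

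\section{Proofs for the Conjectured Threshold}\label{app:full}

We use the matrix Chernoff bound \cite[Section 5]{Tro12} in the following form. If $X_i$ are independent positive semidefinite $n\times n$ matrices with $\|X_i\|\le R$ and $\|\sum_i\E X_i\|\le R$, then for $t\ge e$,
\begin{equation}\label{eq:chernoff}
\mathbb P\Big(\Big\|\sum_iX_i\Big\|\ge tR\Big)\le n(e/t)^t .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
Put $\lambda=p-q$ and
\[
\ell=\lceil n^{1/2-\varepsilon}\rceil,\quad m=\lceil\sqrt n\rceil,\quad d=\lceil k/\ell\rceil,\quad r=\lfloor n/k\rfloor,\quad\eta=n^{-\varepsilon},\quad J=\lceil1/\varepsilon\rceil .
\]
The input is a $k$-PC instance on $\ell m\le n$ vertices, to which Conjecture~\ref{conj} applies. Fix $k$ disjoint \emph{groups} of $r$ vertices in $[n]$. Assign them to the $\ell$ parts of the input so that each part receives $\lfloor k/\ell\rfloor$ or $d$ groups.

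\paragraph{Step 1: Noisy observations.} Consider the following experiment. Let $s\in\{0,1\}^n$ mark one independent, uniformly random vertex in each group. Given $s$, draw independent observations $z_j\sim\N(s,\eta^{-2j}I)$ for $1\le j\le J$, and write $z=(z_1,\dots,z_J)$. Let $\pi_j=\E[s\mid z_1,\dots,z_j]$. By Bayes' rule, the groups remain independent given $z_1,\dots,z_j$, and within each group
\[
\pi_j(a)\ \propto\ \pi_{j-1}(a)\exp\big(\eta^{2j}z_j(a)\big),\qquad\pi_0(a)=1/r .
\]
Set $\Delta_0=\pi_0$ and $\Delta_j=\pi_j-\pi_{j-1}$, and let $\pi=\pi_J=\sum_{j=0}^J\Delta_j$.

Call $z_j$ \emph{good} if $\|z_j\|_\infty\le L\eta^{-j}$. With probability $1-o(1)$ all observations are good. If $z_j$ is good, then $\pi_j(a)=(1+O(L\eta^j))\pi_{j-1}(a)$ for every $a$. So if $z_1,\dots,z_j$ are good,
\begin{equation}\label{eq:post}
\|\pi_j\|_\infty\le2/r\qquad\text{and}\qquad\|\Delta_j\|=O(L\eta^j\sqrt n/r)=O(L\eta^jk/\sqrt n).
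\end{equation}

\paragraph{Step 2: The terms linear in $s$.} For $0\le j\le J$, define $T_jv=\lambda\,\off(v\Delta_j^\top+\Delta_jv^\top)$ if $z_1,\dots,z_j$ are good, and $T_j=0$ otherwise. Since $\lambda k/\sqrt n\le\eta^2$, \eqref{eq:post} gives $\|T_j\|=O(L\eta^{j+2})$. When all observations are good,
\begin{equation}\label{eq:split}
\lambda\,\off(ss^\top)=\lambda\,\off\big((s-\pi)(s-\pi)^\top\big)+\sum_{j=0}^JT_js-\lambda\,\off(\pi\pi^\top).
\end{equation}

For $0\le j<J$, apply Lemma~\ref{lem:lin}(b) to $z_{j+1}$ with the map $T_j$, and call the result $Y_j$. This is allowed because $\eta^{-j-1}\|T_j\|=O(L\eta)\le1/L$. Computing $Y_j$ requires only $z$.

Write $Y_j=T_js+W_j$. Condition on $s$, on $z_1,\dots,z_j$ and on $Y_0,\dots,Y_{j-1}$. This fixes $T_j$ and $W_0,\dots,W_{j-1}$, while $z_{j+1}$ still has law $\N(s,\eta^{-2j-2}I)$. Hence the conditional law of $W_j$ is $\N(0,L^{-2}I)$. It follows that $s,W_0,\dots,W_{J-1}$ are independent.

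\paragraph{Step 3: The clique selects $s$.} The reduction samples $z$ from its marginal law, by running Step 1 and discarding $s$. Then, independently for each input vertex $u$, it samples a vector $b_u\in\{0,1\}^n$. This vector marks one vertex in each group assigned to the part of $u$, chosen independently with probabilities $\pi$.

Work under $H_1$ with $C$ fixed, and \emph{define} $s=\sum_{u\in C}b_u$. Given $z$, this vector has exactly the posterior law. So $(s,z)$ has the joint law of Step 1, and Step 2 applies to this $s$.

Let $B$ be the matrix with columns $c_u=b_u-\E[b_u\mid z]$, so that $Bx=s-\pi$. Condition on good observations. The columns are independent, $\|c_u\|^2\le2d$, and
\[
\sum_u\E[c_uc_u^\top\mid z]=m\operatorname{Cov}(s\mid z)\preceq m\operatorname{diag}(\pi)\preceq\frac{2m}rI\preceq2dI .
\]
By \eqref{eq:chernoff} with $t=L$, we have $\|B\|^2\le2dL$ with probability $1-o(1)$. Moreover, two vectors $b_u$ from the same part coincide with probability at most $(2/r)^{\lfloor k/\ell\rfloor}=2^{-\Omega(n^\varepsilon)}$. So they are all distinct with probability $1-o(1)$. The reduction gives up if some observation is not good or if either of these two events fails.

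\paragraph{Step 4: The centered term.} Let $Ty=\lambda\,\off(B\,D(y)B^\top)$. By Lemma~\ref{lem:diag},
\[
Ty_C=\lambda\,\off\big((s-\pi)(s-\pi)^\top\big),\qquad\|T\|\le8\lambda dL\sqrt{m/\ell}=O(Ln^{-\varepsilon/2})\le L^{-2}.
\]
Apply Lemma~\ref{lem:lin}(a) and (b) to the input graph, and call the result $Y_J$. Given everything that the reduction sampled before, $Y_J$ is within $o(1)$ of $\N(Ty_C,L^{-2}I)$. Shifting the mean by $T_Js$ changes this law by at most $L\|T_Js\|=O(L^2\eta^{J}\sqrt k)=o(1)$. So, at a cost of $o(1)$, we may assume that
\[
Y_J=Ty_C+T_Js+W_J,
\]
where $W_J\sim\N(0,L^{-2}I)$ is independent of $s,W_0,\dots,W_{J-1}$.

\paragraph{Step 5: Rounding and decoding.} The reduction computes $Y=\sum_{j=0}^JY_j-\lambda\,\off(\pi\pi^\top)$. By \eqref{eq:split}, with probability $1-o(1)$,
\[
Y=\lambda\,\off(ss^\top)+W_0+\dots+W_J .
\]
The noise on the right has law $\N(0,(J+1)L^{-2}I)$ and is independent of $s$. Apply Lemma~\ref{lem:lin}(c) with $p_0=q$, which is allowed because $\lambda=o(1)$ and $J$ is constant. Then relabel the vertices uniformly at random. The output graph and the relabeled support of $s$ are jointly within $o(1)$ of $\pd(n,k,p,q)$ and its planted set.

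Since the vectors $b_u$ are distinct, $C$ can be read off from $s$. As in the proof of Corollary~\ref{cor:rec}, an algorithm that recovers the planted set with probability $\delta_n$ gives a test for $k$-PC with Type I+II error at most $1-\delta_n+o(1)$. If $\delta_n$ did not tend to $0$, this would contradict Conjecture~\ref{conj} along a subsequence.
\end{proof}

\end{document}
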